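\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb}

\newcommand{\C}{\mathbf{C}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\dd}{\mathfrak{d}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\osp}{\mathfrak{osp}}
\newcommand{\psl}{\mathfrak{psl}}
\newcommand{\pgl}{\mathfrak{pgl}}
\newcommand{\po}{\mathfrak{po}}
\newcommand{\str}{\operatorname{str}}
\newcommand{\Der}{\operatorname{Der}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\qed}{\hspace*{\fill}$\Box$\par\medskip}
\newenvironment{proof}{\par\noindent{\bf Proof}\quad}{\qed}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{defn}[lemma]{Definition}
\newtheorem{rem}[lemma]{Remark}
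\newtheorem{quest}[lemma]{Question}
\newenvironment{definition}{\begin{defn}\rm}{\end{defn}}
\newenvironment{remark}{\begin{rem}\rm}{\end{rem}}
\newenvironment{question}{\begin{quest}\rm}{\end{quest}}

\begin{document}
\title{On Weight Systems of arbitrary Lie Superalgebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We determine which Vassiliev knot invariants come from finite-dimensional
complex Lie superalgebras, without any assumption of semisimplicity. It is
shown that direct sums of $\gl_N$, $\so_N$ and the exceptional Lie algebras and
superalgebras already give all of them. Consequently there are primitive
invariants in degree $17$, and in every degree from $19$ on, that come from no
Lie superalgebra. Moreover, the proportion of weight systems of degree $n$
that do come from Lie superalgebras tends to zero faster than any power of $1/n$.
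\end{abstract}

\section{Introduction}

By a {\sl diagram} we mean a finite graph with vertices of valency $1$ and $3$,
together with a cyclic order of the half-edges at each trivalent vertex. The
edges ending in univalent vertices are its {\sl legs}, and every component must
have one. The {\sl degree} is half the number of vertices. A connected diagram
of degree $n$ with $u$ univalent vertices has first Betti number $\ell=n-u+1$;
we say that it has $\ell$ {\sl loops}.

The work of Kontsevich \cite{Ko} and Bar-Natan \cite{BN} identifies the
Vassiliev invariants of framed knots of order $n$, modulo those of lower order,
with the linear forms on diagrams of degree $n$ that respect the relations (AS)
and (IHX). These forms are called {\sl weight systems}. The main way to construct
them is to take a Lie algebra, or a Lie superalgebra \cite{Va}, with an invariant
scalar product and to contract its structure constants along the edges.
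Bar-Natan conjectured in \cite{BN} that Lie algebras yield all weight systems.
We are concerned with the generous version of his problem:

\begin{question}\label{quest}
Is every weight system a linear combination of weight systems of
finite-dimensional Lie superalgebras?
\end{question}

\noindent
Up to degree $12$ the answer is yes, and $\gl_N$ and $\so_N$ suffice \cite{K0}.
Vogel \cite{Vo} proved that the answer becomes no if only direct sums of
{\it simple} Lie superalgebras are admitted. His tool was an algebra $\Lambda$
that acts on connected diagrams. Lieberum \cite{Li} refined this result; see
\cite{KS} for a recent account of Vogel's theory. But most Lie superalgebras
with a scalar product are far from semisimple, and no classification of them is
in sight. As far as we know, Question \ref{quest} has remained open for them.

In Kneissler's study of connected diagrams \cite{K1},
legs and pairs of rungs are treated as objects that travel through a diagram.
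The rule for pushing a leg through a subdiagram
(\cite{K1}, Lemma 3.1 a)) resembles our treatment of a leg as a derivation. Nothing
requires the derivation to be inner. So we may keep the legs and shrink the
algebra that runs along the other edges, and we shall see that it shrinks to a
sum of simple ones. The square-tunnelling relation of \cite{K1} leads
to a description of the ladder elements of $\Lambda$ by symmetric polynomials
(\cite{K2}, \cite{Vo}). It supplies the many undetected diagrams that are needed
for our asymptotic result.

Passing from $\g$ to $I^\perp/I$ for an isotropic ideal $I$ is the inverse of the
double extension of \cite{MR} and \cite{BB}. That diagrams with two or more
loops can be blind to a part of the algebra is familiar from $\gl(1|1)$
\cite{FKV} and from the one-loop exactness of BF theory. The undetected element
of degree $17$ is not new either: it is the one known from the semisimple case.
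What we add is the reduction of arbitrary superalgebras to a fixed list, and
the two consequences stated below as Theorems \ref{theo2} and \ref{theo3}.

\section{Results}

We work over $\C$. Subspaces, ideals and submodules of super vector spaces are
always graded. A {\sl metric algebra} is a finite-dimensional Lie superalgebra
with an even, supersymmetric, non-degenerate invariant bilinear form $(\;,\;)$.
The inverse of the form is its {\sl Casimir tensor}.

Let $B$ be the span of all diagrams modulo (AS) and (IHX), and let $P$ be the
subspace spanned by the connected ones. Under disjoint union $B$ is the
symmetric algebra $S(P)$. Let $A$ be the algebra of chord diagrams on a line
modulo the four-term relation. Averaging over all ways to attach the univalent
vertices to the line is an isomorphism of graded vector spaces $\pi:B\to A$,
and it maps $P$ onto the primitive elements. A metric algebra $\g$ defines
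algebra homomorphisms
$$T_\g:\;B\to S(\g)\qquad\mbox{and}\qquad W_\g:\;A\to U(\g),$$
and $W_\g\circ\pi$ is $T_\g$ followed by the Poincar\'e--Birkhoff--Witt
isomorphism. For all this see \cite{BN}, \cite{Va}, \cite{CDM}. Subscripts on
these spaces denote the degree.

\begin{definition}
Let $L_n\subset A_n^*$ be the span of all forms $f\circ W_\g$, where $\g$ is a
metric algebra and $f$ is any linear form on $U(\g)$.
\end{definition}

\begin{remark}
Since $f$ is arbitrary, $L_n$ contains more than the usual supertraces. It also
contains the weight systems given by central characters of modules of infinite
dimension or of superdimension zero.
\end{remark}

\begin{definition}
The following metric algebras are called {\sl standard}:
$$\gl_N,\;\;\so_N\;\;(N\geq5),\qquad G_2,\;F_4,\;E_6,\;E_7,\;E_8,\qquad
G(3),\;\;F(4),\;\;D(2,1;a)\;\;(a\neq0,-1).$$
Each may carry any non-zero multiple of its usual form, which for $\gl_N$ is the
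trace form. Let $K_n\subset P_n$ be the common kernel of the maps $T_\g$ with
$\g$ standard, and let $K:=\bigoplus_n K_n$.
\end{definition}

\begin{theorem}\label{theo1}
We have $T_\g(K)=0$ for every metric algebra $\g$. The space $L_n$ is the
annihilator of $\pi\big((K\cdot B)_n\big)$, and it is spanned by the weight
systems of orthogonal direct sums of standard algebras.
\end{theorem}

\noindent
This allows us to answer Question \ref{quest} in the negative.

\begin{theorem}\label{theo2}
The primitive elements of $A_n$ that are annihilated by $W_\g$ for all metric
algebras $\g$ form the space $\pi(K_n)$, and
$$\dim K_n\;\;\geq\;\;\#\{\,(i,j)\;|\;i,j\geq0,\;\;2i+3j=n-17\,\}.$$
In particular $L_n\neq A_n^*$ for $n=17$ and for all $n\geq19$.
\end{theorem}

\noindent
Nothing is gained by looking for other matrix solutions of the four-term
relation, and the missing invariants can be seen on actual knots:

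\begin{corollary}\label{cor1}
Let $V$ be a finite-dimensional super vector space, and let
$r\in\End V\otimes\End V$ be even and supersymmetric with
$[r_{12},\,r_{13}+r_{23}]=0$. Then the map $A\to\End V$ that places $r$ on every
chord annihilates $\pi(K)$.
\end{corollary}

\begin{corollary}\label{cor2}
Let $Z=\sum Z_n$ be the Kontsevich integral, normalised to be $1$ on the unknot.
For every $M\geq17$ there is a zero-framed knot $k$ with $Z_{17}(k)\neq0$, such
that $W_\g(Z_n(k))=0$ for all metric algebras $\g$ and all $1\leq n\leq M$.
\end{corollary}

\noindent
The bound in Theorem \ref{theo2} is only linear in $n$, whereas $\gl_N$ alone
gives more than $e^{\sqrt n}$ primitive invariants for large $n$ \cite{Da}. One
might therefore expect Lie superalgebras to account for nearly all of $A_n^*$.
The opposite is true.

\begin{theorem}\label{theo3}
For every integer $r\geq1$ there is a constant $C_r$ such that for all $n\geq1$
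$$\frac{\dim L_n}{\dim A_n}\;\;\leq\;\;\frac{C_r}{n^r}\,.$$
\end{theorem}

\begin{remark}
Some restriction on the algebras is unavoidable in such statements, because the
diagrams themselves form a tensor category with a tautological Lie algebra that
detects everything (compare \cite{HV}). We do not know whether $17$ is the
lowest degree in which $K$ is non-zero.
\end{remark}

\section{Legs as derivations}\label{sectred}

Let $R$ be a finitely generated Grassmann algebra. An {\sl $R$-point} of a super
vector space $V$ is an even element of $V_R:=V\otimes R$. A polynomial function
on $V$ is zero if and only if it vanishes at all $R$-points for all $R$. By means
of the form we regard $T_\g(\Gamma)$ as a polynomial function on $\g$.

Throughout this section $\Gamma$ is a connected diagram with $\ell\geq2$ loops.
If two of its legs meet at a vertex, then $\Gamma=0$ by (AS). Otherwise, deleting
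the legs and smoothing the resulting bivalent vertices leaves a connected
trivalent graph, the {\sl core} of $\Gamma$. It has $2\ell-2$ vertices and
$3\ell-3$ edges.

For a metric algebra $\h$ let $\dd(\h)$ be the Lie superalgebra of those
derivations of $\h$ that are skew with respect to the form.

\begin{definition}
For an $R$-point $X$ of $\dd(\h)$ we define $\Gamma(\h,X)\in R$ by contracting
the following even tensors:
\begin{itemize}
\item the form $([a,b],c)$ at every vertex of the core,
\item the form $(Xa,b)$ at every vertex that carries a leg,
\item the Casimir tensor $\Omega$ on every edge that is not a leg.
\end{itemize}
The arguments are read in the cyclic order of the vertex, starting from the leg
if there is one. If two legs meet, we put $\Gamma(\h,X):=0$.
\end{definition}

\noindent
For an $R$-point $x$ of $\h$ we clearly have
$T_\h(\Gamma)(x)=\Gamma(\h,\operatorname{ad}x)$.

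\begin{lemma}\label{lempush}
The value $\Gamma(\h,X)$ respects (AS) and (IHX). As a function of $X$ it is a
$\dd(\h)$-invariant polynomial on $\dd(\h)$.
\end{lemma}
\begin{proof}
(AS) holds because both vertex tensors are skew. If none of the four ends of an
(IHX) relation is a leg, the relation is the Jacobi identity. If exactly one is
a leg, the relation pushes this leg through a vertex, and that is the Leibniz
rule for $X$. If exactly two are legs, one term is zero and the other two, which
contain $X^2$, cancel. If three are legs, all terms are zero. The invariance
follows because the bracket, the form and $\Omega$ are $\dd(\h)$-invariant.
\end{proof}

\subsection{Removing an isotropic ideal}

Let $I\subset I^\perp$ be an ideal of a metric algebra $\g$. Then $I^\perp$ is an
ideal, $\h:=I^\perp/I$ is a metric algebra, and $\g$ acts on $\h$ by skew
derivations. We write $\bar x$ for the derivation induced by $x$.

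\begin{lemma}\label{lemiso}
$T_\g(\Gamma)(x)=\Gamma(\h,\bar x)$ for every $R$-point $x$ of $\g$.
\end{lemma}
\begin{proof}
Put $V_{-1}:=I$ and choose a complement $V_0$ of $I$ in $I^\perp$. Then $V_0$ is
non-degenerate and $I$ is Lagrangian in $V_0^\perp$. Let $V_1$ be a Lagrangian
complement of $I$ in $V_0^\perp$. We obtain $\g=V_{-1}\oplus V_0\oplus V_1$, where
$(V_i,V_j)=0$ unless $i+j=0$. Hence $\Omega\in\bigoplus_iV_i\otimes V_{-i}$.
Expanding $\Omega$ on every edge that is not a leg, we write $T_\g(\Gamma)(x)$ as
a sum over labellings of the half-edges by $-1,0,1$. The two labels on an edge
are opposite, so the sum of all labels is $0$.

Consider a labelling with non-zero contribution. We have $[I,I^\perp]=0$, since
$([I,I^\perp],\g)=(I^\perp,[\g,I])=0$. So if one label at a core vertex is $-1$,
the other two are $+1$. Thus the sum of the labels at a core vertex is
non-negative, and it is zero only for $(0,0,0)$. At a vertex with a leg the sum
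is non-negative too, because $([x,I],I^\perp)=0$.

As the total is $0$, the sum is $0$ at every vertex. All labels at core vertices
are therefore $0$. The label $0$ passes across every edge and every vertex with
a leg. The core has at least one vertex and $\Gamma$ is connected, so all labels
are $0$. Under $V_0\cong\h$ this labelling contributes $\Gamma(\h,\bar x)$.
\end{proof}

\subsection{Removing Grassmann factors}

For Lie algebras Lemma \ref{lemiso} would bring us down to simple and abelian
pieces. For superalgebras there is a third kind. Let $\mathcal E_m$ be the
Grassmann algebra on $\xi_1,\ldots,\xi_m$. We need the following theorem, stated
by Kac \cite{Ka} and proved by Cheng \cite{Ch}.

\begin{itemize}
\item[(KC)] Let $J$ be a finite-dimensional Lie superalgebra with $[J,J]\neq0$,
in which $0$ and $J$ are the only ideals that are stable under all derivations.
Then $J\cong\s\otimes\mathcal E_m$ with $\s$ simple and $m\geq0$. Furthermore
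$$\Der(\s\otimes\mathcal E_m)\;=\;(\Der\s\otimes\mathcal E_m)\;\oplus\;(1\otimes\Der\mathcal E_m).$$
\end{itemize}

\noindent
The derivations $\partial/\partial\xi_i$ do not preserve the obvious isotropic
ideals of $\s\otimes\mathcal E_m$, so the previous argument does not apply. We
get around this by perturbing the derivation and choosing a filtration that
depends on it.

\begin{lemma}\label{lemgrass}
Let $J=\s\otimes\mathcal E_m$ be a metric algebra, with $\s$ simple and $m\geq1$.
Then $\Gamma(J,X)=0$ for every $R$-point $X$ of $\dd(J)$.
\end{lemma}
\begin{proof}
Orient the edges of the core, and let $j_e$ be the number of legs on the edge
$e$. For any even $R$-linear endomorphism $Y$ of $J_R$, skew or not, let
$\Phi(Y)$ be the contraction of the forms $([a,b],c)$ at the core vertices with
the tensors $(Y^{j_e}\otimes1)\,\Omega$ on the core edges. Then
$\Gamma(J,X)=\pm\Phi(X)$.

Put $C:=\mathcal E_m\otimes R$, so that $J_R=\s\otimes C$. By (KC) we have
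$X=X'+\sum_i\eta_i\,\partial/\partial\xi_i$, where $X'$ is $C$-linear and the
$\eta_i\in C$ are odd. For $z\in\C$ let
$$\zeta_i:=\eta_i+z\,\xi_i,\qquad\quad
X_z:=X'+\sum_i\zeta_i\,\frac{\partial}{\partial\xi_i}\,.$$
Since $\Phi(X_z)$ is a polynomial in $z$ and $X_0=X$, it is enough to show that
$\Phi(X_z)=0$ for all but finitely many $z$.

Reduce the $\zeta_i$ modulo the nilpotent maximal ideal of $R$. Except for
finitely many $z$, their linear parts are then a basis of the span of the
$\xi_i$. For such $z$ the $R$-algebra endomorphism $\xi_i\mapsto\zeta_i$ of $C$ is
surjective, hence bijective. Let $\mathfrak m\subset C$ be the ideal generated by
the $\zeta_i$, and let $F^k:=\s\otimes\mathfrak m^k$. A basis of $\s$ multiplied
by the monomials in the $\zeta_i$ is an $R$-basis of $J_R$ adapted to this
filtration. In particular
$$F^{m+1}=0\qquad\mbox{and}\qquad
\operatorname{rank}_RF^k=\dim\s\cdot\sum_{j\geq k}\binom mj.$$
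The derivation $\sum\zeta_i\,\partial/\partial\xi_i$ maps all of $C$ into
$\mathfrak m$, so it preserves each $\mathfrak m^k$. Hence $X_zF^k\subset F^k$.

We have $[F^k,F^l]\subset F^{k+l}$, and $F^l=[F^l,F^0]$ because $\s=[\s,\s]$. By
invariance of the form, $(F^k,F^l)=0$ whenever $k+l>m$. This has two
consequences. First,
\begin{equation}\label{eqvertex}
([F^i,F^j],F^k)\;=\;0\qquad\mbox{for }i+j+k>m.
\end{equation}
Secondly, comparing ranks gives $(F^k)^\perp=F^{m+1-k}$. Writing $\Omega$ with the
adapted basis and its dual basis, we find for all $j\geq0$
\begin{equation}\label{eqedge}
(X_z^j\otimes1)\,\Omega\;\in\;\sum_{k=0}^mF^k\otimes F^{m-k}.
\end{equation}
Now expand $\Phi(X_z)$ according to (\ref{eqedge}). In each term the filtration
indices add up to $m(3\ell-3)$. They are distributed over $2\ell-2$ vertices, and
$m(3\ell-3)>m(2\ell-2)$. So some vertex receives more than $m$, and the term
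vanishes by (\ref{eqvertex}).
\end{proof}

\begin{proposition}\label{propred}
For every metric algebra $\g$ there are simple metric algebras
$\s_1,\ldots,\s_q$ $(q\geq0)$ and homomorphisms $\rho_i:\g\to\dd(\s_i)$ such that
$$T_\g(\Gamma)(x)\;\;=\;\;\sum_{i=1}^q\Gamma\big(\s_i,\rho_i(x)\big)$$
for all connected diagrams $\Gamma$ with at least two loops and all $R$-points
$x$ of $\g$.
\end{proposition}
\begin{proof}
Take a maximal isotropic ideal $I$ and pass to $\h=I^\perp/I$ by Lemma
\ref{lemiso}. By maximality, $\h$ has no non-zero isotropic $\g$-submodule. So
$J\cap J^\perp=0$ for each submodule $J$, and $\h$ is an orthogonal direct sum of
irreducible submodules. These are ideals of $\h$, and different ones commute.
Since $\Gamma$ is connected, $\Gamma(\h,\bar x)$ is the sum of its values on the
summands.

An abelian summand contributes $0$, because the core has a vertex. Any other
summand satisfies the hypothesis of (KC), as $\g$ acts on it irreducibly by
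derivations. By Lemma \ref{lemgrass} it contributes $0$ unless it is simple.
\end{proof}

\section{The simple algebras}\label{sectsimple}

Proposition \ref{propred} does not yet give Theorem \ref{theo1}. The $\s_i$ need
not be standard, and the derivations $\rho_i(x)$ need not be inner. We use the
following parts of Kac's classification and of his computation of the derivation
algebras \cite{Ka}. The invariant form on a simple Lie superalgebra is unique up
to a factor, and the simple metric algebras are these:

\begin{itemize}
\item[a)] The simple Lie algebras, the simple ones among $\fsl(m|m')$
$(m\neq m')$ and $\osp(m|2m')$, and $G(3)$, $F(4)$, $D(2,1;a)$. All their
derivations are inner.
\item[b)] $\psl(m|m)$ with $m\geq3$. Its derivation algebra is $\pgl(m|m)$.
\item[c)] $\psl(2|2)$. Its derivation algebra contains $\pgl(2|2)$. It has even
part $\fsl_2\oplus\fsl_2\oplus\fsl_2$ and odd part $\C^2\otimes\C^2\otimes\C^2$.
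\item[d)] The Hamiltonian algebras $H(2m)$ with $m\geq3$. Let $\po$ be
$\mathcal E_{2m}$ with the Poisson bracket and the form $\int fg$, where $\int$
takes the top coefficient. Then $H(2m)=I^\perp/I$ for $I=\C\cdot1$. Its
derivations are spanned by those induced from $\po$ and by the grading operator,
which multiplies a monomial of length $j$ by $j-2$.
\end{itemize}

\noindent
We also recall the state sum for the classical families.

\begin{lemma}\label{lemsurf}
For every connected diagram $\Gamma$ with $\ell$ loops and $u$ univalent vertices
there are polynomials $F_\Gamma(y_0,y_1,y_2,\ldots)$ and
$G_\Gamma(y_0,y_2,y_4,\ldots)$ with the following property. For every
finite-dimensional super vector space $V$ (with a scalar product, in the second
case), and with the supertrace forms,
\begin{eqnarray*}
T_{\gl(V)}(\Gamma)(x)&=&F_\Gamma(\str1,\,\str x,\,\str x^2,\ldots),\\
T_{\osp(V)}(\Gamma)(x)&=&G_\Gamma(\str1,\,\str x^2,\,\str x^4,\ldots).
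\end{eqnarray*}
Both polynomials have degree at most $\ell+1$ in $y_0$, and they are homogeneous
of weight $u$ if $y_j$ is given the weight $j$.
\end{lemma}
\begin{proof}
This is the expansion by marked surfaces in \cite{BN}. One writes
$\gl(V)=V\otimes V^*$ and $\osp(V)=\bigwedge^2V$. Bracket, form and Casimir tensor
are then composed of symmetries, evaluations and coevaluations of $V$, with
coefficients that do not depend on $V$. So the expansion holds for super vector
spaces as well. It turns $\Gamma$ into a combination of thickenings of $\Gamma$,
each with at most $\ell+1$ boundary curves. A curve that passes $j$ legs
contributes $\pm\str x^j$. On $\osp(V)$ this is zero for odd $j$.
\end{proof}

\begin{proposition}\label{propsimple}
Let $v\in K_n$ be a combination of diagrams with $u$ legs and at least two loops.
Then $v(\s,X)=0$ for every simple metric algebra $\s$ and every $R$-point $X$ of
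$\dd(\s)$.
\end{proposition}
\begin{proof}
Rescaling a form multiplies the value of $v$ by a non-zero number, so
normalisations play no role.

For large $N$ the functions $\operatorname{tr}x^j$ with $1\leq j\leq u$ are
algebraically independent on $\gl_N$, and those with even $j$ are algebraically
independent on $\so_N$. As $v\in K$, the polynomials $F_v$ and $G_v$ vanish after
the substitution $y_0=N$ for all large $N$. Thus $F_v=G_v=0$, and by Lemma
\ref{lemsurf}
\begin{equation}\label{eqclass}
T_{\gl(V)}(v)=0\quad\mbox{and}\quad T_{\osp(V)}(v)=0\qquad\mbox{for all }V.
\end{equation}

\noindent
Case a). The exceptional algebras are standard. The others are covered by
(\ref{eqclass}), since for $m\neq m'$ the algebra $\gl(m|m')$ is the orthogonal
sum of $\fsl(m|m')$ and an abelian ideal.
\smallskip

\noindent
Case b). Apply Lemma \ref{lemiso} to $\gl(m|m)$ and $I=\C\cdot1$. Together with
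(\ref{eqclass}) it shows that $v(\psl(m|m),X)=0$ for all $R$-points $X$ of
$\pgl(m|m)$. This also holds for $m=2$.
\smallskip

\noindent
Case c). Let $\dd=\dd_0\oplus\dd_1$ be the derivation algebra. It acts on the
line of invariant forms by a character, which is trivial because $\dd_0$ is
semisimple. So all derivations are skew, and by Lemma \ref{lempush} the function
$f(X):=v(\psl(2|2),X)$ is an invariant polynomial on $\dd$. Write $f=\sum f_k$,
where $f_k$ has degree $k$ in the odd variables.

The diagonal matrices of $\pgl(2|2)$ form a Cartan subalgebra of $\dd_0$, and we
have just seen that $f_0$ vanishes on it. Since $f_0$ is $\dd_0$-invariant,
$f_0=0$. Suppose that $f_k$, with $k\geq1$, is the lowest non-zero component. Take
the part of degree $k-1$ in the equation expressing invariance under $y\in\dd_1$.
It says that at each $X_0\in\dd_0$ the derivative of $f_k$ in the odd direction
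$[y,X_0]$ is zero. For generic $X_0$ these directions fill $\dd_1$, because $0$
is not a weight of $\C^2\otimes\C^2\otimes\C^2$. So all odd derivatives of $f_k$
vanish, which is absurd. Hence $f=0$.
\smallskip

\noindent
Case d). The form pairs eigenspaces of the grading operator whose eigenvalues add
up to $2m-4\neq0$. So this operator is not skew, and every skew derivation is
induced from $\po$. By Lemma \ref{lemiso} it remains to show $T_{\po}(v)=0$.

Consider on $\mathcal E_{2m}$ the Clifford product with
$\xi_i*\xi_j+\xi_j*\xi_i=\hbar\,\delta_{ij}$. The supercommutator divided by
$\hbar$ depends polynomially on $\hbar$. At $\hbar=0$ it is the Poisson bracket,
up to the choice of a sign. The form $\int f*g=\int fg$ does not depend on
$\hbar$. For $\hbar\neq0$ the Clifford algebra is $\End V$ with
$V=\C^{2^{m-1}|2^{m-1}}$, and $\int$ is a non-zero multiple of the supertrace. So
by (\ref{eqclass}) the value of $v$ is zero for $\hbar\neq0$. Being polynomial in
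$\hbar$, it is zero for $\hbar=0$ too.
\end{proof}

\noindent
{\bf Proof of Theorem \ref{theo1}}\quad
The map $T_\g$ sends a diagram with $u$ univalent vertices to $S^u(\g)$.
Therefore $K_n$ is the direct sum of its parts with a fixed number of loops. By
(AS), the part of $P$ without loops is spanned by the single edge, and the part
with one loop by the wheels with an even number of legs. These are detected by
$\gl_N$. So $K$ is spanned by elements $v$ as in Proposition \ref{propsimple},
and Propositions \ref{propred} and \ref{propsimple} give $T_\g(K)=0$ for every
metric algebra $\g$. Since $T_\g$ is multiplicative, it annihilates the ideal
$K\cdot B$.

It remains to show that each non-zero $b\in B/(K\cdot B)=S(P/K)$ is detected by a
direct sum of standard algebras. Multiplying the form by $c$ multiplies $T_\g$ in
degree $n$ by $c^{-n}$. So the maps $T_\g$, with $\g$ standard, are jointly
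injective on the whole of $P/K$. Their $k$-fold tensor products are then jointly
injective on $(P/K)^{\otimes k}$.

Let $b_k\in S^k(P/K)$ be the highest non-zero component of $b$; we may assume
$k\geq1$. For $\g=\g_1\oplus\cdots\oplus\g_k$ and connected $\Gamma$ we have
$T_\g(\Gamma)=\sum_iT_{\g_i}(\Gamma)$, and no summand has a constant term.
Consider the part of $T_\g(b)\in S(\g_1)\otimes\cdots\otimes S(\g_k)$ that has
positive degree in every factor. It is the image of the full polarisation of
$b_k$ under $T_{\g_1}\otimes\cdots\otimes T_{\g_k}$. This is non-zero for
suitable standard $\g_1,\ldots,\g_k$.
\qed

\section{Elements built from ladders}

Vogel's algebra $\Lambda$ consists of the totally antisymmetric rational
combinations of connected diagrams with three numbered legs. It acts on connected
diagrams by insertion at a trivalent vertex, and the result does not depend on
the vertex. Let $w\in P_2$ be the wheel with two legs, so that $T_\g(w)$ is the
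Killing form, up to sign.

Let $\mathcal S=\Q[t,e_2,e_3]$ be the ring of symmetric polynomials in
$\alpha_1,\alpha_2,\alpha_3$, where $t,e_2,e_3$ are the elementary ones. Put
$$\omega:=\prod_i(t+\alpha_i)\qquad\mbox{and}\qquad
\mathcal S_0:=\Q[t]+\omega\,\mathcal S.$$
We quote three results from \cite{Vo}. The existence of $\varphi$ in (V3) rests on
the ladder relations of \cite{K1} and \cite{K2}; for $G(3)$ and $F(4)$ see also
\cite{PM}.

\begin{itemize}
\item[(V1)] The map $\lambda\mapsto\lambda\cdot w$ embeds $\Lambda_d\otimes\C$
into $P_{d+2}$.
\item[(V2)] Each simple metric algebra $\s$ has a character
$\chi_\s:\Lambda\to\C$ with
$T_\s(\lambda\cdot\Gamma)=\chi_\s(\lambda)\,T_\s(\Gamma)$.
\item[(V3)] There is a homomorphism of graded algebras
$\varphi:\mathcal S_0\to\Lambda$, whose image is generated by the triangle and the
ladder elements $x_n$, such that $\chi_\s\circ\varphi$ is evaluation at the
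following point $(\alpha_1,\alpha_2,\alpha_3)$, up to a common factor that depends
on the form:
\end{itemize}
$$\begin{array}{l|l}
\fsl_N&(-2,\;2,\;N)\\
\so_N&(-2,\;4,\;N-4)\\
G_2,\,F_4,\,E_6,\,E_7,\,E_8&(-2,\;b+4,\;2b+4)\quad\mbox{with }b=-\frac23,\,1,\,2,\,4,\,8\\
G(3),\;F(4)&(-2,\;2,\;2),\quad(-2,\;2,\;3)\\
D(2,1;a)&(1,\;a,\;-1-a)
\end{array}$$

\noindent
{\bf Proof of Theorem \ref{theo2}}\quad
The first assertion is contained in Theorem \ref{theo1}. For the estimate we
start from Vogel's polynomial of degree $15$,
$$\Pi\;:=\;\omega\cdot\prod_{i<j}(\alpha_i+\alpha_j)\cdot
\prod_{i\neq j}(2\alpha_i+\alpha_j)\cdot\prod_i(3\alpha_i-2t).$$
All its multiples in $\mathcal S$ lie in $\mathcal S_0$. For $2i+3j=n-17$ we may
thus define
$$v_{ij}\;:=\;\varphi(\Pi\,e_2^i\,e_3^j)\cdot w\;\in\;P_n.$$
The polynomial $\Pi$ vanishes at the points in the first four rows of the table.
By (V2) and (V3) these algebras annihilate $v_{ij}$, and so does
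$\gl_N=\fsl_N\oplus\C$. The Killing form of $D(2,1;a)$ is zero, so by (V2) this
algebra annihilates $v_{ij}$ as well. Hence $v_{ij}\in K_n$.

Suppose that $\sum c_{ij}v_{ij}=0$. By (V1) we get
$\sum c_{ij}\,\varphi(\Pi e_2^ie_3^j)=0$. Applying the characters of $D(2,1;a)$ for
all $a$, we see that the homogeneous polynomial $\Pi\cdot\sum c_{ij}e_2^ie_3^j$
vanishes on the plane $t=0$. None of the linear factors of $\Pi$ is a multiple of
$t$, and $e_2,e_3$ are algebraically independent on this plane. So all $c_{ij}$
are zero. Finally, every non-negative integer except $1$ has the form $2i+3j$.
\qed

\noindent
{\bf Proof of Corollary \ref{cor1}}\quad
Let $\g\subset\End V$ be the smallest subspace with $r\in\g\otimes\g$. Then
$r=\sum a_i\otimes b_i$ for two homogeneous bases $(a_i)$ and $(b_i)$ of $\g$.
Applying linear forms to the third factor of $[r_{12},r_{13}+r_{23}]=0$, we get
$$[\,y\otimes1+1\otimes y,\;r\,]\;=\;0\qquad\mbox{for all }y\in\g.$$
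So $\sum[y,a_i]\otimes b_i$ lies in $\g\otimes\End V$, which forces
$[y,a_i]\in\g$. Thus $\g$ is a Lie superalgebra, and $r$ is invariant and
non-degenerate. This makes $\g$ a metric algebra with Casimir tensor $r$. The map
in question factors through $W_\g$, and Theorem \ref{theo1} applies.
\qed

\noindent
{\bf Proof of Corollary \ref{cor2}}\quad
On zero-framed knots, $\log Z$ truncated at degree $M$ takes values in
$\bigoplus_{n=2}^M\pi(P_n)$. The values are rational \cite{LM}, and they span this
space by the universality of $Z$. They form a group, since $\log Z$ is additive
under connected sum and every knot has an inverse modulo invariants of order
$\leq M$ \cite{Gu}. The element $\pi(v_{00})$ of degree $17$ is rational. So there
are an integer $c\neq0$ and a knot $k$ with $Z(k)=\exp\big(c\,\pi(v_{00})\big)$ up
to degree $M$. Each $W_\g$ is multiplicative and annihilates $\pi(v_{00})$.
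\qed

\section{Comparing the dimensions}

The idea is that the monomials in the undetected elements are more numerous than
the detected primitive elements. Let us write
$$p_n:=\dim P_n/K_n,\qquad l_n:=\dim L_n,\qquad k_n:=\dim S(K)_n.$$
Theorem \ref{theo1} and $B\cong S(K)\otimes S(P/K)$ give
\begin{equation}\label{eqseries}
l(z):=\sum_nl_nz^n\;=\;\prod_{d\geq1}(1-z^d)^{-p_d},\qquad\quad
\dim A_n\;=\;\sum_{j=0}^nk_j\,l_{n-j}.
\end{equation}

\begin{lemma}\label{lemcount}
There are positive constants $C$ and $c$ such that
\begin{itemize}
\item[a)] $p_n\leq e^{C\sqrt n}$ for all $n\geq1$,
\item[b)] $k_n\geq e^{c\,n^{2/3}}$ for all large $n$.
\end{itemize}
\end{lemma}
\begin{proof}
a) A connected diagram of degree $n$ has $u\leq n+1$ and $\ell\leq n$. Its class
modulo $K_n$ is determined by the following data, which depend linearly on it.

First there are the polynomials $F_\Gamma$ and $G_\Gamma$. By Lemma \ref{lemsurf}
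each lies in a space of dimension at most $(n+2)^2$ times the number of partitions
of $n+1$. The latter number is $e^{O(\sqrt n)}$. Next there are its values for
seven fixed algebras. They lie in $\bigoplus_{u\leq n+1}S^u(\g)$, whose dimension
grows polynomially. Finally there is its value for the family $D(2,1;a)$. In the
usual basis the bracket, the form and the Casimir tensor of this family have
coefficients in $\C[a,a^{-1},(1+a)^{-1}]$. So after multiplication by a common
denominator, the coefficients of the value are polynomials in $a$ of degree
$O(n)$. This is again a space of polynomially bounded dimension.

b) By Theorem \ref{theo2} we have $\dim K_d\geq\lfloor(d-17)/6\rfloor$, and
$K_d\neq0$ for $d\geq19$. Fix a homogeneous basis of $K$ and let
$m:=\lfloor n^{1/3}\rfloor$. If $n$ is large, we can choose
$\lfloor m^2/20\rfloor$ basis elements of degree at most $m$. The product over any
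subset of them has degree at most $n/20$. Complete it to a monomial of degree $n$
by one further basis element, whose degree then exceeds $m$. Different subsets
give different monomials, so $k_n\geq2^{\lfloor m^2/20\rfloor}$.
\end{proof}

\noindent
{\bf Proof of Theorem \ref{theo3}}\quad
Call a power series $\sum_{j\geq1}q_jz^j$ {\sl small} if there is a $C$ with
$0\leq q_j\leq e^{C\sqrt j}$ for all $j$. Small series are closed under sums,
products and the operator $\theta:=z\,d/dz$. By (\ref{eqseries}) we have
$\theta l=q^{(1)}\,l$, where
$$q^{(1)}(z)\;=\;\sum_{j\geq1}\Big(\sum_{d|j}d\,p_d\Big)z^j.$$
This series is small by Lemma \ref{lemcount} a). Putting
$q^{(r+1)}:=\theta q^{(r)}+q^{(r)}q^{(1)}$, we obtain small series with
$\theta^rl=q^{(r)}\,l$ for all $r\geq1$. In other words,
$$n^r\,l_n\;\;=\;\;\sum_{j=1}^nq^{(r)}_j\,l_{n-j}.$$
By Lemma \ref{lemcount} b) there is a $j_0$, depending on $r$, such that
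$q^{(r)}_j\leq k_j$ for $j\geq j_0$. By (\ref{eqseries}) the terms with $j\geq j_0$
add up to at most $\dim A_n$. For the other terms we use
$l_{n-j}\leq l_n\leq\dim A_n$, which holds because $p_1=1$. Altogether
$$n^r\,l_n\;\;\leq\;\;\Big(1+\sum_{j<j_0}q^{(r)}_j\Big)\,\dim A_n.$$
\qed

\begin{remark}
For unframed knots one deletes the generator of degree $1$ from $P$ and replaces
the weight systems by their deframed versions. Theorem \ref{theo3} remains true
with the same proof. Now $q^{(r)}_1=0$, and $l_{n-j}\leq l_n$ still holds for
$j\geq2$, since $\gl_N$ detects primitive elements of degrees $2$ and $3$.
\end{remark}

\end{document}
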